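# Huffman coding in polylogarithmic depth and near-linear work, and the parallel complexity of concave least-weight subsequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an optimal prefix code for $n$ arbitrary positive weights deterministically in $O(\log^3 n)$ depth and $O(n\log^3 n)$ work. Since 1989, the best work bound at polylogarithmic depth had been essentially quadratic. The algorithm uses the block-merging and interlacing method that Chi and Lian introduced for sequential fixed-link shortest paths.

We also settle the corresponding question for the more general concave least-weight subsequence problem. For integer weights with polylogarithmically many bits, near-linear work and polylogarithmic depth suffice. For unrestricted weights given by an oracle they do not: $n^{2-\varepsilon}$ queries force $n^{\Omega(\varepsilon^3)}$ adaptive rounds, even with randomization.

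## 1. Introduction

*Huffman coding* asks, given positive weights $p_1,\dots,p_n$, for a binary tree with leaf depths $\ell_i$ minimizing $\sum_i p_i\ell_i$.

The *concave least-weight subsequence problem* (CLWS) asks for a shortest path from $0$ to $n$ in the graph with an edge of weight $w(i,j)$ for every $0\le i<j\le n$. The weights are given by an oracle and satisfy
$$w(a,c)+w(b,d)\le w(a,d)+w(b,c)\qquad(a<b<c<d).\tag{1}$$

Huffman coding reduces to CLWS after sorting [9], and CLWS takes linear time sequentially [15]. We ask whether these problems can be solved in polylogarithmic depth with near-linear work. Our model is the CREW PRAM with unit-cost arithmetic and comparisons.

### Previous results

The main bounds for exact Huffman coding with arbitrary weights are as follows.

| Source | Depth | Work |
|---|---|---|
| Atallah, Kosaraju, Larmore, Miller, Teng [1] | $O(\log^2 n)$ | $\tilde O(n^2)$ |
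| Larmore, Przytycka [9] | $O(\sqrt n\log n)$ | $O(n^{3/2}\log n)$ |
| Karpinski, Larmore, Nekrich [6], with $p\le n$ processors | $O(np^{-1/2}\log p)$ | $O(np^{1/2}\log p)$ |
| Shen, Wan, Gu, Sun [12], for tree height $H<n$ | $O(H\log n)$ | $O(n\log n)$ |
| **Theorem 1** | $O(\log^3 n)$ | $O(n\log^3 n)$ |

Teng [14] first placed the problem in NC. Recently, Seddighin and Seddighin [11] obtained work close to linear and depth $O(\log n/\log\log n)$ for integer weights of total at most $n^{O(\log n/(\log\log n)^2)}$. As they note, their algorithm is not an NC algorithm in general.

For CLWS, Monge matrix multiplication as in [1] gives polylogarithmic depth with $\tilde O(n^2)$ work, and the bounds of [9] also apply. Ding, Gu and Sun [3] achieve near-linear work, with depth that can be linear in the worst case. Lam and Chan [8] achieve near-linear work and polylogarithmic depth when inequality (1) is reversed.

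### New results

**Theorem 1.** An optimal prefix tree for $n$ positive real weights can be computed deterministically in $O(\log^3 n)$ depth and $O(n\log^3 n)$ work.

**Theorem 2.** CLWS with integer weights in $[-U,U]$, $U\ge1$, can be solved deterministically in $O(\log^5 n\,\log(nU))$ depth and $O(n\log^8 n\,\log(nU))$ work.

**Theorem 3.** Fix $0<\varepsilon<1$ and let $n$ be sufficiently large. Suppose a randomized algorithm makes at most $n^{2-\varepsilon}$ weight queries and, on every CLWS instance, returns a shortest path or its weight with probability at least $2/3$. Then it needs at least $n^{\varepsilon^3/3000}$ adaptive rounds of queries. This holds even for integer weights of at most $n^\varepsilon$ bits.

Thus quadratic work is optimal, up to a factor $n^{o(1)}$, for general CLWS in polylogarithmic depth. In particular, the dependence on $U$ in Theorem 2 cannot be removed, and Theorem 1 cannot come from a black-box CLWS algorithm.

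### Method and credit

Chi and Lian [2] force a path through many boundary vertices and then release the boundaries by merging blocks in pairs. One release changes the optimal number of edges by at most one, and optimal paths with adjacent edge counts interlace.

Section 2 turns this idea into a parallel reduction to layered graphs of linear total size. Sections 3 and 4 solve those layered instances in parallel. Section 5 proves the lower bound.

We also use the reduction of Larmore and Przytycka [9], scaling by reduced costs [4, 7], the dual solutions of the north-west corner rule [5], and the general idea of pointer chasing [10]. Apart from standard parallel primitives and elementary facts about Monge matrices and Huffman's algorithm, we use one result without proof.

A *planar layered digraph* has its vertices on parallel lines. Its edges are noncrossing segments, each directed from one line to the next.

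**Theorem STV** (Subramanian, Tamassia, Vitter [13]). In an $N$-vertex planar layered digraph with nonnegative edge weights, a shortest path between two given vertices can be computed in $O(\log^2N)$ time with $N/\log N$ CREW processors.

## 2. Merging blocks in parallel

In this section, missing edges have weight $+\infty$, and (1) is still assumed. Paths always have finite weight.

**Lemma 4 (releasing a boundary).** Let $(a_0,\dots,a_r)$ be a shortest path from $u=a_0$ to $v=a_m$ followed by a shortest path from $v$ to $t=a_r$, where $0<m<r$. Then there are $q_j\in[a_{j-1},a_j]$ such that $(u,q_1,\dots,q_r,t)$ is a shortest $u$–$t$ path. Here the repetitions $q_1=u$ and $q_r=t$ are allowed, at cost zero.

*Proof.* If some shortest $u$–$t$ path visits $v$, take $q_j=a_j$. Otherwise a shortest path has an edge $(x,y)$ with $x<v<y$.

Call $\pi$ a *parent* of $z$ if $(\pi,z)$ ends a shortest $u$–$z$ path. Adding the distances from $u$ to $\pi$ and $\pi'$ to both sides of (1) gives the following.

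$(*)$ If $z\le z'$ have parents $\pi,\pi'$ respectively and $\pi'<\pi$, then $\pi'$ is a parent of $z$ and $\pi$ is a parent of $z'$.

If $x<a_{m-1}$, then $(*)$ for $v\le y$ makes $a_{m-1}$ a parent of $y$. So we may assume $x\ge a_{m-1}$. By the same argument in the reversed graph, we may then assume $y\le a_{m+1}$.

Let $z\in[a_{j-1},a_j]$, with $2\le j\le m$, have parent $\pi$. If $\pi<a_{j-2}$, apply $(*)$ to $a_{j-1}\le z$. If $\pi>a_{j-1}$, apply it to $z\le a_j$. In every case $z$ has a parent in $[a_{j-2},a_{j-1}]$. Likewise, $u$ is a parent of every reachable $z\in(a_0,a_1]$.

Starting from $q_m=x$, this yields $q_{m-1},\dots,q_1$. The reversed argument yields $q_{m+1}=y,\dots,q_r$. ∎

A *layered instance* consists of ordered sets $X_0,\dots,X_k$, the first and last being singletons, and weight matrices $A_i$ on $X_{i-1}\times X_i$. Its *size* is $\sum_i|X_i|$.

Lemma 4 reduces the merger of two blocks to a shortest-path problem on the layers
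$$\{u\},\ [a_0,a_1],\ \dots,\ [a_{r-1},a_r],\ \{t\},$$
which have size $O(t-u)$. The entries are given by $w$. In addition, $(u,u)$ in the first matrix and $(t,t)$ in the last cost $0$, and each other entry $(a_j,a_j)$ costs $+\infty$. Every path in this instance gives a $u$–$t$ path of the same weight.

Merging adjacent blocks in pairs gives the following.

**Corollary 5.** Suppose we have boundaries $0=v_0<\dots<v_l=n$ and a shortest path across each block $[v_{i-1},v_i]$. Then a shortest $0$–$n$ path can be found in $\lceil\log_2 l\rceil$ rounds. Each round solves independent layered instances of the above form, of total size $O(n)$.

## 3. Huffman coding: proof of Theorem 1

Assume $n\ge2$, sort so that $p_1\le\dots\le p_n$, and put $S(j)=p_1+\dots+p_j$.

Let $y_1\le\dots\le y_{n-1}$ be the weights of the internal nodes created by Huffman's algorithm. Let $z_1\le\dots\le z_{2n-1}$ list all leaves and internal nodes by weight, with internal nodes before leaves in ties. Huffman's algorithm consumes nodes in order of weight, so
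$$y_t=z_{2t-1}+z_{2t}.$$
Put $Y(t)=y_1+\dots+y_t=z_1+\dots+z_{2t}$. The optimal cost is $Y(n-1)$.

### 3.1 The path formulation

We rederive the reduction of [9]. On the vertices $0,\dots,n-1$, include an edge $(s,t)$ of weight $S(2t-s)$ whenever $2t-n\le s<t$.

The quantity $Y(s)+S(2t-s)$ is the weight of $2t$ distinct nodes, so it is at least $Y(t)$. Equality holds when $s$ is the number $s(t)$ of internal nodes among $z_1,\dots,z_{2t}$. The pair $(s(t),t)$ is an edge, because $y_t>z_{2t}$ and there are only $n$ leaves. Hence the distance from $0$ to $t$ is $Y(t)$.

Any shortest path $0=s_0<\dots<s_D=n-1$ gives an optimal tree. Put $a_j=s_j-s_{j-1}$, $b_j=2s_j-s_{j-1}$ and $a_0=b_0=0$.

The first $s_{j-1}$ internal nodes and the first $b_j$ leaves weigh $Y(s_j)$ together, so they form a lightest set of $2s_j$ nodes. Thus $p_{b_j}\le z_{2s_j}<y_{s_j}$. The corresponding set for $j+1$ contains internal node $s_j$, hence every strictly lighter node. Therefore $b_{j+1}\ge b_j$. The last edge must start at $n-2$, so $a_D=1$ and $b_D=n$.

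Create $a_j$ internal nodes on level $j$. Since $2a_j=a_{j-1}+(b_j-b_{j-1})$, their children can be the internal nodes of level $j-1$ together with the leaves $b_{j-1}+1,\dots,b_j$. This tree costs $\sum_jS(b_j)=Y(n-1)$, and each node finds its parent by binary search and index arithmetic.

### 3.2 Two candidate predecessors suffice

Let $L(x)=\#\{i:p_i\le x\}$ and $I(x)=\#\{t:y_t\le x\}$. Define
$$F(x)=\sum_{j\ge1}2^{-j}L(x/2^j),\qquad\text{so that}\qquad F(x)=\tfrac12\bigl(L(x/2)+F(x/2)\bigr).\tag{2}$$

**Lemma 6.** $|I(x)-F(x)|<1$ for all $x>0$.

*Proof.* Exactly $N=L(x/2)+I(x/2)$ nodes weigh at most $x/2$. If $2t\le N$ then $y_t\le x$, and if $2t-1>N$ then $y_t>x$. So $|I(x)-N/2|\le1/2$, and (2) gives
$$|I(x)-F(x)|\le\tfrac12+\tfrac12|I(x/2)-F(x/2)|.$$
Both functions vanish for $x<2p_1$, so the claim follows by induction. ∎

**Lemma 7.** All the numbers $\lfloor F(p_i)\rfloor$ can be computed in $O(\log^2 n)$ depth and $O(n\log^2n)$ work.

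*Proof.* The function $F$ is a nondecreasing, right-continuous step function that tends to $n$ from below. Let $x_t=\min\{x:F(x)\ge t\}$ for $1\le t<n$, and let $x_t=0$ for $t\le0$. It suffices to compute the $x_t$ and then use binary search.

Let $\tilde F$ be the sum of the first $\lceil\log_2n\rceil+2$ terms of $F$. Then $\tilde F\le F\le\tilde F+1/4$. Tabulate $\tilde F$ by sorting its $O(n\log n)$ jump points $2^jp_i$ and taking prefix sums.

Let $\alpha_t$ and $\beta_t$ be the least $x$ with $\tilde F(x)\ge t-1/4$ and $\tilde F(x)\ge t$, respectively. Then $\alpha_t\le x_t\le\beta_t$. A jump of $L(x/2)$ raises $\tilde F$ by at least $1/2$. So on $[\alpha_t,\beta_t)$, the function $L(x/2)$ has the constant value $c_t=L(\alpha_t/2)$.

If $c_t\le t$, then $F(x)<L(x/2)\le t$ on this interval, and $x_t=\beta_t$.

Otherwise put $t'=2t-c_t<t$. On this interval, (2) shows that $F(x)\ge t$ exactly when $x\ge2x_{t'}$. Hence
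$$x_t=\operatorname{median}(\alpha_t,\,2x_{t'},\,\beta_t).$$

The pointers $t\mapsto t'$ form a forest whose roots have known values. Maps $x\mapsto\operatorname{median}(\alpha,\gamma x,\beta)$ with $\gamma>0$ are closed under composition, and two of them compose in constant time. Pointer jumping therefore computes all $x_t$. ∎

The integers $r_i=i+\lfloor F(p_i)\rfloor$ are strictly increasing. Leaf $i$ has position $i+I(p_i)$ in the list $z$. By Lemma 6, this position is $r_i$ or $r_i+1$.

Let $\hat s(t)$ count the integers in $[1,2t]$ that are not among the $r_i$. Only a leaf with $r_i=2t$ can be miscounted, so
$$s(t)\in\{\hat s(t),\hat s(t)+1\}.$$
Keep only the edges $(s,t)$ with
$$\mathrm{lo}(t):=\max(\hat s(t),2t-n)\ \le\ s\ \le\ \min(\hat s(t)+1,t-1)=:\mathrm{hi}(t).$$
This preserves all distances from $0$, and both $\mathrm{lo}$ and $\mathrm{hi}$ are nondecreasing.

The sparse graph satisfies (1). Indeed, if $(a,d)$ and $(b,c)$ are kept, monotonicity shows that $(a,c)$ and $(b,d)$ are kept too. The inequality then follows from the convexity of $S$.

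### 3.3 The merging instances can be made planar

To start Corollary 5, follow $\mathrm{lo}$ from $n-1$ to $0$ by pointer jumping, and take the visited vertices as boundaries. Inside a block $[\mathrm{lo}(t),t]$, every edge starts at $\mathrm{lo}(t)$ or $\mathrm{lo}(t)+1$. So at most two paths cross the block, and we compare them directly.

Now consider a layered instance arising in a merger. Its first and last matrices are stars, which are planar. In each other matrix, the finite entries of a column lie in at most two consecutive rows. Call these rows the column's *support*. Both ends of the nonempty supports are nondecreasing from column to column.

We replace each such matrix by $\lceil\log_2(n+1)\rceil$ intermediate planar layers that preserve its entries as distances.

For consecutive rows $x,x+1$, let $t_1<\dots<t_m$ be the columns with support $\{x,x+1\}$. Put $\theta_i=w(x,t_i)-w(x+1,t_i)$. By (1), $\theta_1\le\dots\le\theta_m$. Write $M_0=x$, $M_{m+1}=x+1$ and $\theta_0=0$.

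Each intermediate layer copies the preceding layer by edges of weight zero. Between neighbours $M_l,M_r$ with $r>l+1$, it also inserts a vertex $M_i$, where $i=\lfloor(l+r)/2\rfloor$. This vertex has two edges from the preceding layer:
$$M_l\to M_i\ \text{ of weight }\theta_i-\theta_l,\qquad M_r\to M_i\ \text{ of weight }0.$$
No edges cross. By induction and the monotonicity of the $\theta_i$, each $M_i$ with $1\le i\le m$ is at distance $\theta_i$ from $x$ and at distance $0$ from $x+1$. No other row reaches it.

From the last intermediate layer, join $M_i$ to $t_i$ with weight $w(x+1,t_i)$. Join the copy of $x$ to each column $t$ with support $\{x\}$, with weight $w(x,t)$. These edges do not cross, because the supports are monotone. All row-to-column distances now equal the matrix entries.

All source-to-sink paths have the same number of edges, so we may add a constant to make the weights nonnegative.

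One round of Corollary 5 thus produces planar layered digraphs with $O(n\log n)$ vertices in total. Building them by prefix sums and applying Theorem STV takes $O(\log^2n)$ depth and $O(n\log^2n)$ work. There are $O(\log n)$ rounds. This proves Theorem 1. ∎

## 4. Integer weights: proof of Theorem 2

A matrix is *Monge* if $A(x,y)+A(x',y')\le A(x,y')+A(x',y)$ whenever $x<x'$ and $y<y'$. The min-plus product $A\otimes B$ of Monge matrices is Monge.

Apply Corollary 5, starting with blocks of length one. An infinite entry $(a_j,a_j)$ lies in the last row and first column of its matrix. Replacing it by $3(n+1)U$ keeps the matrix Monge, and no shortest path uses it. Theorem 2 therefore follows from the next statement.

**Proposition 8.** A layered instance of size $N$ with integer Monge matrices bounded by $U$ in absolute value can be solved in $O(\log^4N\log(NU))$ depth and $O(N\log^7N\log(NU))$ work.

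Append singleton layers so that $k=2^H$ with $H\ge1$, and add $U$ to all entries. We maintain that all entries are nonnegative integers and that every vertex is within distance $\Delta$ of the source. Initially $\Delta=2kU$. Each phase replaces $\Delta$ by $\lfloor\Delta/2\rfloor$.

### 4.1 Compressing a Monge matrix

Suppose $r$ is a nondecreasing map from rows to columns, and $r(x)$ can be found by scanning row $x$ over any interval known to contain it. A *monotone search* finds $r$ at the middle row and recurses on both halves in parallel. It takes $O(\log N)$ rounds. The cells read in one round form a *chain*, meaning a sequence nondecreasing in both coordinates. Leftmost or rightmost row minima of a Monge matrix can be found this way, as can column minima.

Put
$$\eta=\frac1{4H},\qquad \tau=\frac{\Delta}{4k},\qquad \psi(c)=(1-\eta)\min(c,\Delta)-\tau.$$
Let $\Theta$ be the set of integers in $[\tau,\Delta]$ with at most $\lceil\log_2(8H)\rceil$ significant binary digits. Then $K=|\Theta|=O(H^2)$. For every integer $c\ge0$, rounding $\min(c,\Delta)$ down gives some $\theta\in\Theta\cup\{0\}$ with $\psi(c)\le\theta\le c$.

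Call a matrix of the form $f(x)+g(y)$ a *plane*.

**Lemma 9.** For a nonnegative integer Monge matrix $C$, there is a Monge matrix $\hat C$ that is the maximum of $2K+1$ integer planes and satisfies
$$\max(0,\psi(C))\le\hat C\le C.$$
It can be found by $O(K)$ monotone searches in $C$, run in $O(1)$ parallel batches.

*Proof.* Let $C$ be $p\times q$. Subtract the row minima and then the column minima, to be added back at the end. This is harmless, since $\psi(c+e)\le\psi(c)+e$ for $e\ge0$. Now every row and every column contains a zero.

*Ordered planes.* Write $T\preceq T'$ if $T'-T$ is nonincreasing in $x$ and nondecreasing in $y$. The maximum of a family of planes totally ordered by $\preceq$ is Monge.

To see this, let $T$ attain the maximum at $(x,y)$ and $T'$ at $(x',y')$, where $x<x'$ and $y<y'$. If $T\preceq T'$, then $T(x,y)+T'(x',y')\le T'(x,y')+T(x',y)$. If $T'\preceq T$, the same sum is at most $T(x,y')+T'(x',y)$.

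*Staircases.* A nondecreasing $r$ with $r(0)=1$ and $r(p)=q$ defines the staircase of cells with $r(x-1)\le y\le r(x)$. A unique plane $T_r$ agrees with $C$ on it, and prefix sums along the staircase compute this plane.

Horizontal differences of $C$ are nonincreasing in $x$, and vertical differences are nonincreasing in $y$. Summing horizontal differences along a row, away from the staircase, gives $T_r\le C$. Comparing the steps of two staircases shows that $r\le r'$ implies $T_r\preceq T_{r'}$.

*Zeros.* If $(x,y')$ and $(x',y)$ are zeros with $x<x'$ and $y<y'$, then so are $(x,y)$ and $(x',y')$. It follows that $(p,q)$ is a zero, that the zeros of each row form an interval, and that the right end $z(x)$ of this interval is nondecreasing.

Suppose $x<p$, and either $y>z(x)$ or $y=q$. Then column $y$ has a zero in a row after $x$, and row $x+1$ has a zero in a column at most $y$. Comparing with the differences at these zeros gives
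$$C(x+1,y)\le C(x,y),\qquad C(x+1,y+1)\ge C(x+1,y)\quad(\text{if }y<q).\tag{3}$$
Similarly, row $1$ is nondecreasing.

*Level sets.* For $\theta\in\Theta$, let $r_\theta(x)$ be the least $y>z(x)$ with $C(x,y)\ge\theta$, or $q$ if there is none. By (3), $r_\theta$ is nondecreasing, so a monotone search finds it.

Also by (3), $C$ does not increase along vertical steps of this staircase and does not decrease along horizontal steps. Thus $0\preceq T_{r_\theta}$, and these planes increase with $\theta$ in the order $\preceq$. If $y>z(x)$ and $C(x,y)\ge\theta$, then
$$T_{r_\theta}(x,y)\ge T_{r_\theta}(x,r_\theta(x))=C(x,r_\theta(x))\ge\theta.$$

Reversing the order of both rows and columns gives $K$ ordered planes $\preceq0$ that do the same for cells to the left of the zeros. Let $\hat C$ be the maximum of these $2K$ planes and $0$. ∎

### 4.2 One phase

For each dyadic interval $J\subseteq\{1,\dots,k\}$, let $G_J$ be the min-plus product of the $A_i$ with $i\in J$. We compute approximations $M_J$ from the bottom up. Put $M_{\{i\}}=A_i$. If $J$ has halves $J_1,J_2$, obtain $M_J$ by applying Lemma 9 to $M_{J_1}\otimes M_{J_2}$.

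The function $\min(\cdot,\Delta)$ is subadditive on nonnegative numbers. So for $|J|=2^j$, induction gives
$$(1-\eta)^j\min(G_J,\Delta)-(2^j-1)\tau\ \le\ M_J\ \le\ G_J.\tag{4}$$

Define row vectors $\phi_0=0$ and $\phi_i=\phi_{i'}\otimes M_J$, where $J=(i',i]$ is the longest dyadic interval ending at $i$. They can be computed in $H+1$ rounds, in order of decreasing $|J|$.

The vector $\phi_{i-1}\otimes A_i$ equals $\phi_{i'}$ multiplied by the matrices of a dyadic partition of $J$. Since always $M_J\le M_{J_1}\otimes M_{J_2}$, we get
$$\phi_i\le\phi_{i-1}\otimes A_i.\tag{5}$$
Let $D_i\le\Delta$ be the vector of distances to $X_i$. By (4),
$$\phi_i\ge(1-\eta)^HD_i-k\tau\ge D_i-\Delta/2.$$

Replace $A_i(x,y)$ by $A_i(x,y)+\phi_{i-1}(x)-\phi_i(y)$, storing only the accumulated potentials. The new matrices are Monge and, by (5), nonnegative. Shortest paths are unchanged, and all distances are now at most $\lfloor\Delta/2\rfloor$.

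After $O(\log(NU))$ phases, $\Delta=0$. Every vertex other than the source then has an incoming edge of weight zero. Column minima and pointer jumping give a shortest path.

It remains to bound the cost of a phase. Products are never written out. To evaluate $A\otimes B$ on a chain of cells $(x_i,z_i)$, find the row minima of the Monge matrix
$$(i,y)\mapsto A(x_i,y)+B(y,z_i).$$
An entry of a compressed matrix costs $O(K)$ work.

Suppose the three layers bounding $J_1$ and $J_2$ have total size $m$. Then computing $M_J$ takes $O(mK^2\log^2N)$ work and $O(\log^3N)$ depth. The values of $m$ sum to $O(N)$ on each of the $H$ levels, and computing the $\phi_i$ is cheaper. A phase therefore takes $O(N\log^7N)$ work and $O(\log^4N)$ depth. This proves Proposition 8 and Theorem 2. ∎

## 5. The lower bound: proof of Theorem 3

Fix integers $a\ge144$ and $h\ge1$. Consider the tree of height $h$ in which every internal node has $a$ *left* children $L_p$ and $a^2$ *right* children $R_{p,s}$, where $1\le p,s\le a$. We call $p$ the *class* of $R_{p,s}$. Some leaves are marked.

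- A node is *loaded* if a marked leaf is reachable from it by zero or more right moves.
- A node is *complete* if it is a marked leaf, or if its children $L_p$ and $R_{p,s}$ are both complete for some $p,s$.
- A marking is *admissible* if every node has at most one loaded left child.

The *search problem* is to distinguish, by querying the leaves of an admissible marking, a complete root from a root that is not loaded. Informally, the left children must be solved first, to learn which class of right children matters.

### 5.1 Embedding the search problem in CLWS

**Lemma 10.** For $n\ge(75a)^h$, each admissible marking determines a CLWS instance on $0,\dots,n$ with integer weights of $O(2^h\log a+\log n)$ bits. Each weight depends on the mark of at most one fixed leaf. The optimum is $-1$ if the root is complete, and at least $0$ if the root is not loaded.

*Proof.* Put $k_m=5^m$ and $b_m=(2a+1)^m$. For each node $v$ of height $m$ we define integer costs $c^v_i(x,d)$, for $1\le i\le k_m$ and integers $x,d$ with $|d|<b_m/2$.

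A *loop* is a sequence of positions $0=x_0,x_1,\dots,x_{k_m}=0$ whose steps lie in this range. Its cost is $\sum_ic^v_i(x_{i-1},x_i-x_{i-1})$. We maintain three properties.

**(a)** Each cost depends on the mark of at most one fixed leaf.

**(b)** Let $c,\bar c$ be the cost functions of any two marked trees of height $m$. For all $i,x,\bar x$ and all $d$ with $d\pm1$ in range,
$$\bar c_i(\bar x,d)-\bar c_i(\bar x,d-1)\le c_i(x,d+1)-c_i(x,d).$$

**(c)** Every loop costs at least $-1$, and at least $0$ if $v$ is not loaded. If $v$ is complete, some loop costs $-1$.

For a leaf, let $c_1(x,0)$ be $-1$ if the leaf is marked and $0$ otherwise.

*Construction.* Let $k=k_{m-1}$ and $b=b_{m-1}$. Let $U\ge1$ bound the absolute values of all costs at height $m-1$, over all markings. Put
$$P=kb,\qquad B=4kU,\qquad M=BP,\qquad W=3a^2M+1.$$
Split the $5k$ steps into five blocks of $k$ steps each. For step $i$ of block $J$, write uniquely
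$$d=tb+d',\quad|d'|<b/2,\qquad\qquad x-(i-1)tb=gP+x',\quad|x'|<P/2.$$
We call $t\in[-a,a]$ the *slope* of the step. Put $\varphi(d)=2td-bt^2$, and give the step the cost
$$W_J\bigl(B\varphi(d)+c_i^{[J,g,t]}(x',d')\bigr),\qquad W_1=W_5=W,\quad W_2=W_3=W_4=1.$$
The symbol $[J,g,t]$ is interpreted as follows, where $1\le p,s\le a$.

- $[1,0,p]$ and $[5,-p,p]$ denote $L_p$.
- $[3,s,-p]$ denotes $R_{p,s}$.
- Every other triple with $J\in\{1,3,5\}$ denotes an unmarked tree of height $m-1$.
- For $J\in\{2,4\}$, the function $c^{[J,g,t]}$ is zero.

We also charge a toll at the position reached after each of the first four blocks. If this position is $gP$ with $|g|\le a$, the four tolls are respectively
$$W-(W+1)Mg^2,\qquad -Mg^2,\qquad -Mg^2,\qquad W-WMg^2.$$
At any other position, the toll is a constant large enough to make the cost of the loop positive. Each toll is added to the next step. It does not depend on $d$, so it does not affect (b). Property (a) is clear.

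*Proof of (b).* The increment of $\varphi$ is $2t$ within slope $t$, and $2t+1$ on passing from slope $t$ to $t+1$. If $d-1,d,d+1$ have the same slope, (b) follows by induction. Otherwise the second increment of $B\varphi$ exceeds the first by at least $B\ge4U$, which covers the four child terms.

*Proof of (c).* Consider a block that leads from $gP$ to $(g+t)P$. Every step satisfies $\varphi(d)\ge2td-bt^2$, with equality if its slope is $t$ and a gap of at least $1$ otherwise. The right-hand sides sum to $Pt^2$.

If every step has slope $t$, the positions $x'$ form a loop of height $m-1$, and every such loop arises this way. The block then costs $W_J$ times the sum of $Mt^2$ and the cost of that loop under $c^{[J,g,t]}$. If some step has another slope, the block costs at least $W_J(Mt^2+B-kU)\ge W_JMt^2$.

In either case the block costs at least $W_J(Mt^2+o_J)$, where $o_J=-1$ if $[J,g,t]$ is a loaded child and $o_J=0$ otherwise.

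Let the positions after the first four blocks be $g_1P,\dots,g_4P$, with all $|g_J|\le a$. Including tolls, the loop costs at least
$$W(2+o_1+o_5)+o_3+ME,\tag{6}$$
where
$$E=(g_2-g_1)^2+(g_3-g_2)^2+(g_4-g_3)^2-g_1^2-g_2^2-g_3^2\ \ge\ -3a^2.$$
Unless $o_1=o_5=-1$, expression (6) is at least $W-1-3a^2M=0$.

If $o_1=o_5=-1$, admissibility forces $g_1=p$ and $g_4=-p$ for the same $p$. Then $E=(g_3-g_2+p)^2$, so (6) is at least $o_3$. Moreover, $o_3=-1$ only if $v$ is loaded.

Finally, if $L_p$ and $R_{p,s}$ are complete, the choice $(g_1,\dots,g_4)=(p,s,s-p,-p)$ attains cost $-1$. This proves (c).

One level replaces $U$ by at most $U^2a^{O(m)}$. Hence the costs at the root have $O(2^h\log a)$ bits.

*From loops to a layered instance.* Now let $k,b,U,c$ refer to the root. Take $X_0=X_k=\{0\}$, and $X_i=\{x:|x|<kb/2\}$ otherwise. Put
$$A_i(x,y)=\begin{cases}c_i(x,y-x),&|y-x|<b/2,\\ 4kU\bigl(|y-x|-\tfrac{b-1}2\bigr)^2,&\text{otherwise.}\end{cases}$$
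The Monge inequality for adjacent rows and columns is (b) when all four steps are in range. Otherwise the quadratic penalty supplies a slack of at least $4kU\ge4U$. So each $A_i$ is Monge. A path that uses a penalized step has positive weight.

There are at most $k^2b\le(75a)^h$ vertices. Append singleton layers $\{0\}$, joined by edges of weight zero, until there are $n+1$.

*From the layered instance to CLWS.* Order the vertices by layer and then by position. For any $x\in X_i$ and $y\in X_j$, put $e=j-i-1$ and
$$w(x,y)=\mathbf 1_{e=0}\,A_j(x,y)+\Lambda_1e(y-x)+\Lambda_2e^2.$$
Consider the Monge inequality for two consecutive rows and two consecutive columns.

- If each pair lies within a layer, the last two terms cancel.
- If exactly one pair crosses between layers, these terms supply a slack of $\Lambda_1$.
- If both pairs cross, the last term supplies a slack of $2\Lambda_2$.

Choose $\Lambda_1$ at least four times a bound on all $|A_j|$, and $\Lambda_2$ a sufficiently large $n^{O(1)}$ multiple of $\Lambda_1$. Then (1) holds, and every path containing an edge with $e\ne0$ has positive weight. The lemma follows from (a) and (c). ∎

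### 5.2 The search problem needs many rounds

**Lemma 11.** Let $u>0$ and $\lambda\ge1$. Suppose an algorithm solves the search problem with probability at least $2/3$ using at most
$$Q\le\frac{(a/4)^{h+u}}{10\cdot6^h}$$
queries. Then it needs at least $(2-1/\lambda)^h\lambda^{-u}$ rounds.

*Proof.* We generate a random marking from the bottom up. Every leaf $\ell$ is *usable*, with $\operatorname{end}(\ell)=\ell$. Each internal node $v$ tosses a fair coin and proceeds as follows.

1. If the coin shows heads and at least $a/4$ left children are usable, choose one uniformly. Call it $v0=L_p$, and mark $\operatorname{end}(v0)$. This leaf is the *needle* of $v$.
2. If, in addition, at least $a/4$ right children of class $p$ are usable, choose one uniformly and call it $v1$. Declare $v$ usable, and put $\operatorname{end}(v)=\operatorname{end}(v1)$.

We realize the two choices by two independent uniform reals at each node.

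By induction and Hoeffding's inequality, each node is usable with probability at least $\frac12(1-e^{-a/72})^2\ge\frac13$.

The marking is admissible, since only $v0$ can be a loaded left child of $v$. The root is not loaded. By induction, a usable node whose end is marked is complete. So if the root is usable, adding the single mark $\operatorname{end}(\mathrm{root})$ gives an admissible marking with a complete root.

Run the algorithm without this last mark. Given any such marking with a usable root, it must query $\operatorname{end}(\mathrm{root})$ with probability at least $1/3$. Hence
$$\Pr[\text{the root is usable and its end is queried}]\ge1/9.\tag{7}$$

When the root is usable, the choices $v\mapsto v0,v1$ define a complete binary tree of *true* nodes. For a true node $v$, let $T(v)$ be the first round in which $\operatorname{end}(v)$ is queried, or $\infty$ if there is none. Call an internal true node $v$ *open in round $t$* if $T(v0)\ge t$.

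Call the run *lucky* if some true leaf is queried in a round in which both of the following hold:

- all ancestors at which its path turns left are open;
- at least $u$ ancestors at which its path turns right are open.

*Step 1: lucky runs have probability at most $1/10$.* Fix a pattern that labels each depth as left, selected right, or unselected right, with at least $u$ depths selected. There are at most $3^h$ patterns.

Fix a leaf $\ell$ whose path has these turns. Let $Z$ be the set of nodes on its path labelled left or selected right. Let $\mathcal E_\ell$ be the event that $\ell$ is true and is queried while all nodes of $Z$ are open.

Let $\omega$ consist of the algorithm's random bits, all randomness at nodes off the path, and the coin and first real of each path node outside $Z$.

The needle of a node depends only on its coin, its first real, and the subtrees of its left children. Hence $\omega$ determines the set $\mathcal M$ of needles of all nodes outside $Z$. It also determines the event $\mathcal G_\ell$ that the algorithm queries $\ell$ when run on $\mathcal M$. We use three facts.

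- The event $\mathcal E_\ell$ implies $\mathcal G_\ell$. The real run and the run on $\mathcal M$ receive the same answers until a needle of a node in $Z$ is queried.
- We have $\Pr[\ell\text{ is true}\mid\omega]\le(4/a)^{h+u}$. To see this, expose the remaining randomness from the bottom up. Each path node must choose the next one, and each selected node must first choose the matching class. Each of these choices succeeds with conditional probability at most $4/a$.
- We have $\Pr[\mathcal G_\ell]\le2^h\Pr[\ell\text{ is queried}]$. Independently of $\omega$, all coins in $Z$ show tails with probability at least $2^{-h}$, and then the real marking is $\mathcal M$.

Together these give
$$\Pr[\mathcal E_\ell]\le2^h(4/a)^{h+u}\Pr[\ell\text{ is queried}].$$
Summing over leaves and patterns bounds the probability of a lucky run by $6^h(4/a)^{h+u}Q\le1/10$.

By (7), some run has a usable root, has $T(\mathrm{root})<\infty$, and is not lucky. Fix such a run.

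*Step 2: this run is long.* For a true node $v$, let $r_t(v)$ count its proper ancestors at which the path to $v$ turns right and which are open in round $t$.

Call $v$ *timely* if $T(v)<\infty$ and all proper ancestors at which its path turns left are open in round $T(v)$. For timely $v$, put
$$\Phi(v)=\sum_{t=1}^{T(v)}\lambda^{u-r_t(v)}.$$
Let $\mu=2-1/\lambda$, so that $\mu\le\lambda$. We claim that $\Phi(v)\ge\mu^m$ for every timely node of height $m$.

For a leaf, $r_{T(v)}(v)<u$ because the run is not lucky. So the last summand is at least $1$.

For an internal node, $T(v1)=T(v)$, so $v1$ is timely. Also,
$$r_t(v0)=r_t(v),\qquad r_t(v1)=r_t(v)+\mathbf 1_{t\le T(v0)}.$$
If $T(v0)\ge T(v)$, then $\Phi(v)=\lambda\Phi(v1)\ge\mu^m$. Otherwise $v0$ is timely as well, and
$$\Phi(v)=\Phi(v1)+(1-1/\lambda)\Phi(v0)\ge\mu^m.$$
This proves the claim. The root is timely, so $T(\mathrm{root})\,\lambda^u\ge\mu^h$. ∎

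### 5.3 Choice of parameters

Put
$$\delta=\varepsilon/2,\qquad a=\lceil2^{42/\varepsilon}\rceil,\qquad h=\lfloor\log_{75a}n\rfloor,\qquad u=(1-\delta)h.$$
Then
$$n^{2-\varepsilon}\le(75a)^2\bigl(75^2a^{2-\varepsilon}\bigr)^h,\qquad \frac{(a/4)^{h+u}}{10\cdot6^h}\ge\frac1{10}\Bigl(\frac{2^{21}}{96}\,a^{2-\varepsilon}\Bigr)^h.$$
Since $2^{21}/96>3\cdot75^2$, Lemma 11 permits $Q=2n^{2-\varepsilon}$ for large $n$.

By Lemma 10, a CLWS algorithm solves the search problem with no additional queries or rounds. If it returns a path rather than its weight, one further round of at most $n$ queries gives the weight.

Take $\lambda=1+x$ with $x=\delta/4$. Then
$$\frac{2-1/\lambda}{\lambda^{1-\delta}}=\frac{1+2x}{(1+x)^2}\,(1+x)^\delta\ge e^{-x^2+\delta x/2}=e^{\varepsilon^2/64}.$$
For large $n$ we have $\frac{\varepsilon}{50}\log_2n\le h\le\frac{\varepsilon}{42}\log_2n$. So the algorithm needs at least
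$$e^{\varepsilon^2h/64}-1\ \ge\ n^{\varepsilon^3/3000}$$
rounds. The weights have $O(2^h\log a+\log n)\le n^\varepsilon$ bits. This proves Theorem 3. ∎

We have not optimized the logarithmic factors in Theorems 1 and 2. For unrestricted CLWS, the exact exponents in the tradeoff between work and depth remain open.
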